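\documentclass[a4paper,10pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\io}{\int_\Omega}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ddt}{\frac{d}{dt}}

\begin{document}

\title{The critical mass of the two-dimensional\\ Keller--Segel--Navier--Stokes system is $4\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider the fully parabolic system
\[
\left\{
\begin{aligned}
n_t+u\cdot\nabla n&=\Delta n-\nabla\cdot(n\nabla c),\\
c_t+u\cdot\nabla c&=\Delta c-c+n,\\
u_t+(u\cdot\nabla)u&=\Delta u+\nabla P+n\nabla\phi,\qquad \nabla\cdot u=0
\end{aligned}
\right.\tag{$\star$}
\]
in a smoothly bounded planar domain, with no-flux conditions for $n$, $c$ and the no-slip condition for $u$. Generalized solutions are known to exist globally if the mass $m=\int n$ is less than $2\pi$. We prove that the true threshold is $4\pi$, for every domain, potential $\phi$ and initial velocity. If $m\le4\pi$, all classical solutions are global, and they are bounded if $m<4\pi$. For each $m>4\pi$, some solutions blow up in finite time. If $m<8\pi$, every finite-time blow-up creates exactly one Dirac mass, which lies on the boundary and has weight exactly $4\pi$. The last two statements appear to be new even without fluid.

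The proofs combine a Trudinger--Moser type inequality with a virial estimate to bound the negative part of the free energy by the logarithm of its dissipation. No symmetry is assumed.
\end{abstract}

\section{Introduction}
Cells that move towards a chemical which they secrete themselves tend to aggregate. The standard description of this process is due to Keller and Segel \cite{KS}. In a liquid, both the cells and the signal are carried by the flow, and the weight of the cells drives the flow in turn (cf.\ \cite{Tuval}). This leads to the system
\begin{equation}\label{sys}
\left\{
\begin{aligned}
n_t+u\cdot\nabla n&=\Delta n-\nabla\cdot(n\nabla c), &&x\in\Omega,\ t>0,\\
c_t+u\cdot\nabla c&=\Delta c-c+n, &&x\in\Omega,\ t>0,\\
u_t+(u\cdot\nabla)u&=\Delta u+\nabla P+n\nabla\phi,\quad \nabla\cdot u=0,\quad &&x\in\Omega,\ t>0
\end{aligned}
\right.
\end{equation}
for the cell density $n$, the signal concentration $c$, the velocity $u$ and the pressure $P$. The gravitational potential $\phi$ is given.

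Without fluid, the planar problem is governed by the conserved mass $m=\io n$. Solutions are global and bounded if $m<4\pi$ (cf.\ \cite{NSY}, \cite{GZ}). For $m>4\pi$ with $m\notin4\pi\mathbb N$, unbounded solutions were found in \cite{HW} and \cite{SS}, by an argument that cannot decide whether blow-up takes finite or infinite time. Finite-time blow-up is known for radial solutions of mass above $8\pi$ (cf.\ \cite{HV}, \cite{Miz}) and, without symmetry, for the parabolic--elliptic simplification (cf.\ \cite{Nagai}). An isolated blow-up point carries a Dirac mass of weight at least $8\pi$, or $4\pi$ on the boundary (cf.\ \cite{NSS}). The exact weights have mainly been studied in the parabolic--elliptic case (cf.\ \cite{Suzuki}).

Less is known for \eqref{sys}. Winkler \cite{W20} constructed global generalized solutions for $m<2\pi$. Classical solutions of large mass have been obtained after adding logistic damping (cf.\ \cite{TW}) or weakening the sensitivity (cf.\ the recent works \cite{Le}, \cite{AH}). Sharp thresholds are available for a parabolic--elliptic model in $\R^2$ in which buoyancy is replaced by the force $n\nabla c$, so that an exact energy identity holds (cf.\ \cite{GH}, \cite{LWZ}). Buoyancy itself can remove blow-up altogether when the fluid obeys Darcy's law (cf.\ \cite{HKY}). To our knowledge it has remained open whether solutions of \eqref{sys} stay smooth up to mass $4\pi$, and whether they can blow up above this mass.

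\paragraph{Main results.} Let $\Omega\subset\R^2$ be a bounded domain with smooth boundary, not necessarily convex, and let $\phi\in W^{2,\infty}(\Omega)$. We prescribe
\begin{equation}\label{bc}
\partial_\nu n=\partial_\nu c=0,\quad u=0\quad\text{on }\partial\Omega,\qquad (n,c,u)(\cdot,0)=(n_0,c_0,u_0),
\end{equation}
where, with $A$ denoting the Stokes operator in $L^2_\sigma(\Omega)$,
\begin{equation}\label{data}
0\le n_0\in C^0(\Ob),\quad m:=\io n_0>0,\quad 0\le c_0\in W^{1,\infty}(\Omega),\quad u_0\in D(A^\vartheta),\quad \vartheta\in(\tfrac12,1).
\end{equation}
Let $T\in(0,\infty]$ be the maximal existence time of the classical solution (Lemma \ref{local}), and let
\[
F(n,c):=\io n\ln n-\io nc+\frac12\io\big(|\nabla c|^2+c^2\big).
\]

\begin{theorem}\label{thm1}
Let $\Omega$, $\phi$ and $u_0$ be as above.
\begin{itemize}
\item[(i)] If $m\le4\pi$, then $T=\infty$. If $m<4\pi$, then $n$, $c$ and $u$ are bounded in $\Omega\times(0,\infty)$.
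\item[(ii)] For every $m>4\pi$ there are $n_0,c_0$ as in \eqref{data} with $T<\infty$. If $4\pi<m<8\pi$, then for each $M>0$ there is $K>0$ such that $T<\infty$ for all data of mass $m$ with $\io c_0\le M$ and $F(n_0,c_0)\le-K$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm2}
Suppose that $m<8\pi$ and $T<\infty$. Then there are a point $x_*\in\partial\Omega$ and a nonzero, nonnegative measure $\omega_0$ without atoms such that
\begin{equation}\label{collapse}
n(\cdot,t)\overset{*}{\rightharpoonup}4\pi\delta_{x_*}+\omega_0\quad\text{in }C^0(\Ob)^*\text{ as }t\nearrow T.
\end{equation}
The same holds for the solutions of arbitrary mass constructed in Theorem \ref{thm1} (ii).
\end{theorem}

The choice $\phi\equiv0$, $u_0\equiv0$ gives the fluid-free system. We make no claim about boundedness for $m=4\pi$.

\paragraph{Complications: Loss of monotonicity and lack of symmetry.} Without fluid, $F$ decreases at a rate $D$, defined in \eqref{fgD}. Transport adds an error of size $\io(n+|\nabla c|^2)|u|^2$. This is delicate near blow-up, since $\|\nabla c\|_{L^2}$ diverges and a point force generates an unbounded velocity.

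In addition, the energy method for finite-time blow-up introduced in \cite{W13} requires a sublinear bound for $-F$ in terms of $D$. In that work the bound rests on pointwise estimates for radial functions, which are not available here.

\paragraph{Main ideas.} We build on the method of Heihoff \cite{H}, which was inspired by \cite{W20}. There the Trudinger--Moser and Jensen inequalities give a duality estimate. It turns weak information on a logarithmic gradient of $n$ into control of $\io n\ln n$, and then of the work done by buoyancy.

We apply this duality estimate to separate parts of $n$. A virial estimate shows that, below a length scale determined by $D$, the density can only concentrate in a single core at the boundary, whose mass hardly exceeds $4\pi$. The duality estimate with its sharp constant handles the core and leads to
\[
F\ge-C\ln(2+D).
\]
Applied to the interior part of $n$, it controls buoyancy as in \cite{H}. Near the wall, the no-slip condition and Hardy's inequality take over. For Theorem \ref{thm2} we return to the logarithmic gradient: surplus mass around the core would leave a fixed amount of mass behind at each of infinitely many scales.

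Several other ingredients are borrowed. The symmetrized virial identity comes from the parabolic--elliptic theory (cf.\ \cite{Nagai}, \cite{Suzuki}), and the analysis of cores is modeled on that of the Liouville equation (cf.\ \cite{BM}, \cite{LS}). The lower bound for means of $\ln n$ follows Moser \cite{Moser}.

\section{Classical solutions and bounds that depend only on the mass}
We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, $d(x):=\operatorname{dist}(x,\partial\Omega)$ and $n(E):=\int_{E\cap\Omega}n$. When a function on $\Omega$ is integrated over a disc, the disc is intersected with $\Omega$.

We start from the standard local theory (cf.\ \cite[Lemma 2.1]{W12}, and \cite{TW} for the present signal equation).

\begin{lemma}\label{local}
Problem \eqref{sys}--\eqref{data} has a unique maximal classical solution, up to the normalization of $P$, with
\[
(n,c,u)\in C^0\big([0,T);C^0(\Ob)\times W^{1,4}(\Omega)\times D(A^\vartheta)\big).
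\]
Its components lie in $C^{2,1}(\Ob\times(0,T))$, and $n>0$, $c\ge0$ for $t>0$. If $T<\infty$, then
\begin{equation}\label{norm}
\|n\|_\infty+\|c\|_{W^{1,4}(\Omega)}+\|A^\vartheta u\|_2
\end{equation}
is unbounded on $(0,T)$. Moreover, $\io n=m$ and $\io c\le\max\{m,\io c_0\}$.
\end{lemma}

However strongly the cells concentrate, the velocity stays bounded in each $L^p$ with $p<\infty$.

\begin{lemma}\label{fluid}
For $p\in(2,\infty)$ there is $C=C(p,\Omega,\phi,m,u_0)$ such that $\|u(t)\|_p\le C$ for all $t<T$.
\end{lemma}
\begin{proof}
Let $\mathcal P$ be the Helmholtz projection and $\sigma:=\frac{2p}{p-2}$. By duality, the smoothing estimates for the Stokes semigroup (cf.\ \cite{Giga}) give
\begin{equation}\label{stokes}
\|e^{-tA}\mathcal Ph\|_p\le Ct^{-1+\frac1p}\|h\|_1,\qquad \|e^{-tA}\mathcal P\nabla\cdot H\|_p\le Ct^{-1+\frac1\sigma}\|H\|_{p/2}.
\end{equation}
Hence $v(t):=\int_0^te^{-(t-s)(A+L)}\mathcal P(n\nabla\phi)\,ds$ satisfies $\|v\|_q\le C(q)L^{-1/q}$ for $L\ge1$ and $2<q<\infty$. The function $U:=u-v$ solves $U_t+AU=Lv-\mathcal P(u\cdot\nabla)u$, so
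\[
\frac12\ddt\|U\|_2^2+\|\nabla U\|_2^2=\io(u\cdot\nabla)U\cdot v+L\io v\cdot U\le(\|U\|_4+\|v\|_4)\|v\|_4\|\nabla U\|_2+L\|v\|_2\|U\|_2.
\]
Fix $L$ so large that $\|U\|_4\|v\|_4\le\frac14\|\nabla U\|_2$. Then $\ddt\|U\|_2^2+\|\nabla U\|_2^2\le C$, and $\|U\|_2$ is bounded. Since $\|U\|_p^\sigma\le C\|U\|_2^{\sigma-2}\|\nabla U\|_2^2$, the function $y:=1+\|u\|_p$ satisfies $\int_Iy^\sigma\le K_1$ on all intervals $I\subset(0,T)$ of length at most $1$.

For $0\le t-s\le1$, Duhamel's formula and \eqref{stokes} yield $y(t)\le Cy(s)+C(t-s)^{1/\sigma}\sup_{[s,t]}y^2$. By continuity, there is $\varepsilon\in(0,1)$ such that
\begin{equation}\label{kato}
(t-s)y^\sigma(s)\le\varepsilon\quad\text{implies}\quad y(t)\le Cy(s).
\end{equation}
With $s=0$, this covers $t\le t_0:=\varepsilon y^{-\sigma}(0)$. For $t>t_0$, some $s\in[t-t_0,\,t-t_0e^{-K_1/\varepsilon}]$ satisfies the hypothesis of \eqref{kato}, since otherwise $\int_{t-t_0}^ty^\sigma>K_1$. For this $s$ we have $y^\sigma(s)\le e^{K_1/\varepsilon}/t_0$, which bounds $y(t)$.
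\end{proof}

Two consequences will be needed.

\begin{lemma}\label{semi}
(a) If $\|n\|_2+\|\nabla c\|_2$ is bounded on $(0,T)$, then so is \eqref{norm}, and $T=\infty$.

(b) If $T<\infty$, there is $C>0$ such that $\int_{B_r(x)}|\nabla c(t)|\le Cr$ for all $x\in\Ob$, $r>0$ and $t<T$.
\end{lemma}
\begin{proof}
We use the $L^q$--$L^r$ estimates for the Neumann heat semigroup (cf.\ \cite[Lemma 1.3]{W10}).

(a) Take suprema over $(0,T')$ with $T'<T$. As $\|u\cdot\nabla c\|_2\le\|u\|_6\|\nabla c\|_3\le C\|\nabla c\|_4^{2/3}$, Duhamel's formula gives $\sup\|\nabla c\|_4\le C+C\sup\|\nabla c\|_4^{2/3}$. Next,
\[
\sup\|n\|_\infty\le C+C\sup\|n(\nabla c+u)\|_3\le C+C\sup\|n\|_\infty^{11/12}.
\]
Finally, choose $p$ with $\vartheta':=\frac12+\frac1p<\vartheta$. Then $\|(u\cdot\nabla)u\|_2\le C\|u\|_p\|A^{\vartheta'}u\|_2$, which yields $\sup\|A^\vartheta u\|_2\le C+C\sup\|A^\vartheta u\|_2^{\vartheta'/\vartheta}$. All constants are independent of $T'$.

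(b) We have $\|\nabla e^{t\Delta}\psi\|_q\le Ct^{-\frac32+\frac1q}\|\psi\|_1$ for $t\le T$ and $1\le q\le\infty$. Take $q=\frac32$ and use $\|u\cdot\nabla c\|_1\le C\|\nabla c\|_{3/2}$. The singular Gronwall lemma then bounds $\|\nabla c\|_{3/2}$, and hence $\|n-u\cdot\nabla c\|_1$. For $r\le1$, the cases $q=1$ and $q=\infty$ now give
\[
\int_{B_r(x)}|\nabla c(t)|\le Cr^{3/2}\|\nabla c_0\|_4+C\int_0^T\min\{s^{-1/2},r^2s^{-3/2}\}\,ds\le Cr.
\]
For $r>1$, the bound for $\|\nabla c\|_{3/2}$ suffices.
\end{proof}

\section{A priori estimates}
Fix $m,M>0$ and $\eta,r_0\in(0,1]$. Up to Lemma \ref{coupling}, time plays no role. There $(n,c)$ is any pair in $C^2(\Ob)^2$ with
\[
n>0,\quad c\ge0,\quad \partial_\nu c=0,\quad \io n=m,\quad \io c\le M,
\]
and $C$ depends only on $\Omega,m,M,\eta,r_0$. We put
\begin{equation}\label{fgD}
f:=\Delta c-c+n,\qquad g:=\sqrt n\,\nabla(\ln n-c),\qquad D:=\|f\|_2^2+\|g\|_2^2.
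\end{equation}
Our main hypothesis will be
\begin{equation}\tag{H}\label{H}
n\big(B_{r_0}(x)\cup B_{r_0}(y)\big)\le8\pi-\eta\qquad\text{for all }x,y\in\Ob.
\end{equation}
It is automatic if $m\le8\pi-\eta$.

We split $c=z-w$, where $-\Delta z+z=n$ and $-\Delta w+w=f$ with Neumann conditions. Then
\begin{equation}\label{split}
F(n,c)=F(n,z)+\tfrac12\|w\|_{W^{1,2}}^2,\qquad F(n,z)=\io n\ln n-\tfrac12\|z\|_{W^{1,2}}^2.
\end{equation}
We have $\|w\|_{W^{2,2}}\le C\|f\|_2$, $\|z\|_1=m$ and $\|w\|_1\le m+M$. The Green function of this Neumann problem satisfies
\begin{equation}\label{green}
0\le G(x,y)\le C\Big(1+\ln_+\frac1{|x-y|}\Big),\qquad|\nabla_xG(x,y)|\le\frac C{|x-y|}.
\end{equation}
In particular, $\|z\|_2\le C$ and $\|\nabla z\|_q\le C(q)$ for $q<2$.

\subsection{Estimates based on the Trudinger--Moser inequality}
Part (a) of the next lemma is the first inequality of \cite[Lemma 3.2]{H}, rearranged. We recall its proof to show that convexity is not needed.

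\begin{lemma}\label{TM}
(a) There is $K=K(\Omega)$ such that for all $\varphi\in W^{1,2}(\Omega)$, $0\le\psi\in L^\infty(\Omega)$ and $a>0$,
\begin{equation}\label{tm}
\io\psi\varphi\le\frac1a\Big[\io\psi\ln\psi+K\Big]+\Big\{\io\psi\Big\}\Big(\frac a{8\pi}\io|\nabla\varphi|^2+\frac1{|\Omega|}\io\varphi\Big).
\end{equation}
(b) If $n(B_{r_0}(x))\le4\pi-\eta$ for all $x\in\Ob$, then $F(n,c)\ge\frac1C\big(\io n\ln n+\io|\nabla c|^2\big)-C$.
\end{lemma}
\begin{proof}
(a) By \cite[Proposition 2.3]{CY}, we have $\io e^{2\pi\xi^2}\le K$ whenever $\io\xi=0$ and $\|\nabla\xi\|_2\le1$. Young's inequality then gives
\[
\ln\io e^{a\varphi}\le\frac{a^2}{8\pi}\io|\nabla\varphi|^2+\frac a{|\Omega|}\io\varphi+\ln K.
\]
With $m':=\io\psi$, Jensen's inequality yields $a\io\psi\varphi\le\io\psi\ln\frac\psi{m'}+m'\ln\io e^{a\varphi}$. It remains to note that $m'\ln\frac K{m'}\le K$.

(b) Partition $\Omega$ into finitely many sets $E_j\subset B_{r_0/4}(x_j)$, and choose $\zeta_j\in C_0^\infty(B_{r_0/2}(x_j);[0,1])$ equal to $1$ on $E_j$. If $\zeta_j(x)\ne0$, then $E_j\subset B_{r_0}(x)$. Therefore $\sum_jn(E_j)\zeta_j^2\le4\pi-\eta$. Apply \eqref{tm} to $\psi=n1_{E_j}$ and $\varphi=\zeta_jc$, and sum over $j$. Using $\|c\|_2^2\le\varepsilon\|\nabla c\|_2^2+C(\varepsilon)M^2$ for the terms containing $\nabla\zeta_j$, we obtain
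\[
\io nc\le\frac1a\io n\ln n+\frac{a(4\pi-\eta/2)}{8\pi}\io|\nabla c|^2+C(a).
\]
Now choose $a>1$ with $a(4\pi-\eta/2)<4\pi$.
\end{proof}

We will often combine \eqref{tm} with another consequence of Jensen's inequality:
\begin{equation}\label{jensen}
\io\psi\ln\psi\le m\ln(1+\|\psi\|_2^2)+1\qquad\text{if }\psi\ge0\text{ and }\io\psi\le m.
\end{equation}

\subsection{Local estimates in conformal charts}
Let $B_r^+$ be the upper half of the disc $B_r(0)$. By the Riemann mapping theorem, the Kellogg--Warschawski theorem and compactness, there are $R\in(0,1]$ and $\ell\ge1$ with the following property. For each $x_0\in\partial\Omega$ there is a conformal map $\Phi=\Phi_{x_0}:B_R^+\to\Omega$, smooth up to the boundary, such that
\begin{itemize}
\item $\Phi$ is $\ell$-bi-Lipschitz and $|\Phi''|\le\ell$;
\item $\Phi(0)=x_0$, and the flat side is mapped into $\partial\Omega$;
\item the image of $\Phi$ contains $\Omega\cap B_{R/\ell}(x_0)$.
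\end{itemize}
Set $\gamma:=\min\{\frac R{8\ell},\frac1{2\ell^2}\}$. We call $\rho\in(0,\gamma r_0]$ \emph{admissible} if
\begin{equation}\label{adm}
\|g\|_2\le\rho^{-1}\qquad\text{and}\qquad\|\nabla w\|_{L^4(B_\rho(x))}\le M\rho^{-1/2}\quad\text{for all }x\in\Ob.
\end{equation}
Any smaller radius is then admissible too. We may assume that $M$ exceeds the constant in $\|\nabla w\|_4\le C(\Omega)\|f\|_2$. Then
\[
\rho_D:=\frac{\gamma r_0}{2+D}
\]
is always admissible.

Fix an admissible $\rho$. For a function $\psi$ on $\Omega$, let $\tilde\psi$ be the even extension of $\psi\circ\Phi$ to $B_R(0)$, and extend $|\Phi'|$ evenly as well. Put $N:=|\Phi'|^2\tilde n$ in $B_R(0)$ and $N:=0$ elsewhere, and let $Z:=-\frac1{2\pi}\ln|\cdot|*N$. Then $\int_{\R^2}N\le2m$. In $V:=B_{R/2}(0)$, the function $N$ is positive and Lipschitz, and
\begin{equation}\label{chart}
\nabla N=N(\nabla Z+b)+\sqrt N\,h,\qquad\|h\|_{L^2(V)}\le\frac C\rho,\qquad\sup_{a\in V}\|b\|_{L^4(V\cap B_{2\rho}(a))}\le\frac C{\sqrt\rho}.
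\end{equation}
Indeed, take $h:=\sqrt N\,\nabla(\ln\tilde n-\tilde c)$ and $b:=\nabla(\tilde z-Z)-\nabla\tilde w+\nabla\ln|\Phi'|^2$. Because of the Neumann condition, $\Delta(\tilde z-Z)=|\Phi'|^2\tilde z$ in all of $B_R(0)$. As $\tilde z$ and $Z$ are bounded in $L^2(B_R(0))$, it follows that $\|\tilde z-Z\|_{W^{2,2}(V)}\le C$. The bounds in \eqref{chart} now follow from \eqref{adm}.

If $d(x)\ge\frac R{4\ell}$, then \eqref{chart} holds in the same way for $N:=n1_{B_{R/(4\ell)}(x)}$ and $V:=B_{R/(8\ell)}(x)$. In both cases we call $(N,V)$ a \emph{chart}. The following virial estimate singles out the mass $8\pi$ in a chart, which corresponds to $4\pi$ at the boundary of $\Omega$.

\begin{lemma}\label{virial}
In a chart, let $r\le\rho$ and $B_{2r}(a)\subset V$. Then $\mu(r):=\int_{B_r(a)}N$ satisfies
\[
\mu(r)\,|\mu(r)-8\pi|\le C\Big(\Theta(r)+\frac r\rho+\rho^{-1/2}\big\||\cdot-a|\,N\big\|_{L^{4/3}(B_{2r}(a))}\Big),
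\]
where $\Theta(r):=\int_{|x-a|>r}\frac r{|x-a|}N(x)\,dx$. Moreover, $\int_0^\infty\Theta(r)\frac{dr}r\le2m$.
\end{lemma}
\begin{proof}
The last claim is Fubini's theorem. For the first, let $a=0$ and test \eqref{chart} with $X(x):=x\zeta(|x|/r)$. Here $\zeta$ is a smooth cutoff with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. We have $\int\nabla N\cdot X=-2\mu(r)+O(\Theta(r))$, and by symmetrization
\[
\int N\nabla Z\cdot X=-\frac1{4\pi}\iint\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^2}N(x)N(y)\,dx\,dy.
\]
The kernel equals $1$ on $B_r\times B_r$. Elsewhere its modulus is at most $Cr/\max\{|x|,|y|\}$. So this term equals $-\frac{\mu(r)^2}{4\pi}+O(\Theta(r))$. H\"older's inequality bounds the terms with $h$ and $b$.
\end{proof}

This yields a local regularity statement with the optimal mass thresholds.

\begin{lemma}\label{eps}
Let $\rho$ be admissible, $0<r\le\rho$ and $x\in\Ob$. Suppose that
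\[
n(B_r(x))\le4\pi-\eta,\qquad\text{or that}\qquad r\le d(x)\ \text{ and }\ n(B_r(x))\le8\pi-\eta.
\]
Then $\|n\|_{L^2(B_{\gamma r}(x))}\le C/r$.
\end{lemma}
\begin{proof}
We first show that, in any chart,
\begin{equation}\label{claim}
r\le\rho,\quad B_{2r}(a)\subset V,\quad\int_{B_{2r}(a)}N\le8\pi-\eta\qquad\text{imply}\qquad\|N\|_{L^2(B_r(a))}\le C/r.
\end{equation}
Define $\lambda(\xi)>0$ by $\lambda(\xi)\|N\|_{L^2(B_{\lambda(\xi)}(\xi))}=1$. This function is $1$-Lipschitz. Let $H$ be the maximum of $(2r-|\xi-a|)/\lambda(\xi)$ over $\overline{B_{2r}(a)}$. Then $\lambda\ge r/H$ on $B_r(a)$, so by a covering argument it suffices to prove $H\le C$.

Assume $H\ge8$. Let $y$ be a maximum point, and write $\lambda=\lambda(y)$. Then $B_{H\lambda}(y)\subset B_{2r}(a)$, so $\lambda\le2\rho/H$. By maximality, $\lambda(\cdot)\ge\lambda/2$ on $B_{H\lambda/2}(y)$. Covering by discs of radius $\lambda/2$ gives
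\begin{equation}\label{cover}
\|N\|_{L^2(B_{k\lambda}(y))}\le\frac{Ck}\lambda,\quad\text{hence}\quad\|N\|_{L^{4/3}(B_{k\lambda}(y))}\le C\sqrt{\frac k\lambda},\qquad\text{for }1\le k\le\frac H2.
\end{equation}
Apply the Hardy--Littlewood--Sobolev inequality to the part of $N$ in $B_{2\lambda}(y)$, and the mass bound to the rest. This shows $\|\nabla Z\|_{L^4(B_\lambda(y))}\le C\lambda^{-1/2}$. Since $2\nabla\sqrt N=\sqrt N(\nabla Z+b)+h$, we infer $\|\nabla\sqrt N\|_{L^2(B_\lambda(y))}\le C/\lambda$. With $\mu$ centered at $y$, the Gagliardo--Nirenberg inequality gives
\[
\lambda^{-2}=\|\sqrt N\|_{L^4(B_\lambda(y))}^4\le C\mu(\lambda)\Big(\|\nabla\sqrt N\|_{L^2(B_\lambda(y))}^2+\lambda^{-2}\mu(\lambda)\Big)\le C\mu(\lambda)\lambda^{-2}.
\]
Thus $\mu(\lambda)\ge1/C$. Let $k:=H^{1/4}\le H/4$. For $s\in[\lambda,k\lambda]$, Lemma \ref{virial} and \eqref{cover} yield
\[
\frac\eta C\le\mu(s)(8\pi-\mu(s))\le C\Theta(s)+Ck^{3/2}\sqrt{\lambda/\rho}\le C\Theta(s)+CH^{-1/8}.
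\]
Integrating against $ds/s$, we find $\ln H\le C+CH^{-1/8}\ln H$. This proves \eqref{claim}.

If $d(x)\ge\frac R{4\ell}$, the lemma follows at once. Otherwise, use the chart at a boundary point nearest to $x$, and put $a:=\Phi^{-1}(x)$, so that $|a|<R/4$. The $N$-mass of $B_{r/\ell}(a)$ is at most $2n(B_r(x))$. If $r\le d(x)$, this disc lies in the upper half-plane, and its mass is at most $n(B_r(x))$. So \eqref{claim} bounds $N$ on $B_{r/(2\ell)}(a)$, which contains the preimage of $\Omega\cap B_{\gamma r}(x)$.
\end{proof}

\subsection{A lower bound for the energy in terms of its dissipation}
Under \eqref{H} there is room for only one core. We now show that its excess over $4\pi$ is summable over all small scales.

\begin{lemma}\label{core}
Assume \eqref{H}, and let $\rho$ be admissible. There are $x_0\in\partial\Omega$ and $s_0\in(0,\rho]$ such that, with $s(x):=\min\{|x-x_0|+s_0,\rho\}$ and $E_r:=\Phi_{x_0}(B_r^+)$,
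\begin{gather}
\|n\|_{L^2(B_{\gamma s(x)/16}(x))}\le\frac C{s(x)}\qquad\text{for all }x\in\Ob,\label{iso}\\
\int_0^\rho\big(n(E_r)-4\pi\big)_+\frac{dr}r\le C.\label{dini}
\end{gather}
\end{lemma}
\begin{proof}
Let $s_0$ be the smallest radius in $(0,\rho]$ such that $n(B_{s_0}(x_0))\ge4\pi-\frac\eta2$ for some $x_0\in\partial\Omega$. If there is none, take $s_0=\rho$ and any $x_0\in\partial\Omega$. We claim that
\[
n(B_{s(y)/4}(y))\le4\pi-\tfrac\eta2\qquad\text{for all }y\in\partial\Omega.
\]
If $s(y)<4s_0$, this follows from minimality. Otherwise $s_0<\rho$ and $|y-x_0|\ge s(y)-s_0\ge\frac{s(y)}4+s_0$. The disc is then disjoint from $B_{s_0}(x_0)$, and the claim follows from \eqref{H}.

Now let $x\in\Ob$ and $r:=s(x)/16$. If $r\le d(x)$, the second alternative of Lemma \ref{eps} holds. If not, then $B_r(x)\subset B_{s(y)/4}(y)$ for a nearest boundary point $y$, because $s$ is $1$-Lipschitz. So the first alternative holds with $\eta/2$. This proves \eqref{iso}.

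In the chart at $x_0$, \eqref{iso} gives $\|N\|_{L^2(B_{2r}\setminus B_r)}\le C/r$ for $r\le\rho$. Summing over dyadic annuli, we obtain $\||\cdot|N\|_{L^{4/3}(B_{2r})}\le C\sqrt r$. Here $\mu(r)=2n(E_r)$, so Lemma \ref{virial} yields
\[
(n(E_r)-4\pi)_+\le C\Theta(r)+C\sqrt{r/\rho}.
\]
Integration gives \eqref{dini}.
\end{proof}

Combined with the sharp constant in \eqref{tm}, this gives our central inequality.

\begin{lemma}\label{loj}
If \eqref{H} holds, then $F(n,c)\ge-C\ln(2+D)$.
\end{lemma}
\begin{proof}
Use Lemma \ref{core} with $\rho=\rho_D$. Let $r_1\le\rho$ be maximal with $n(E_{r_1})\le4\pi$, and put $E:=E_{r_1}$. By \eqref{tm} with $\psi=n1_E$, $\varphi=z$ and $a=1$,
\[
\int_Enz\le\int_En\ln n+\frac12\io|\nabla z|^2+C.
\]
Together with \eqref{split} and $n\ln n\ge-1$, this shows
\[
F(n,c)\ge F(n,z)\ge-C-\int_{\Omega\setminus E}nz.
\]
For $x\in\Omega$ and $r:=\gamma s(x)/16$, the bounds \eqref{green} and \eqref{iso} give
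\[
z(x)\le C\ln\frac1r+C\int_{B_r(x)}\ln\frac r{|x-y|}\,n(y)\,dy\le C\ln\frac1r+Cr\|n\|_{L^2(B_r(x))}\le C\ln\frac1{s(x)}.
\]
We have $s\ge\rho/\ell$ outside $E_\rho$, and $s(\Phi(\xi))\ge|\xi|/\ell$ for $\xi\in B_\rho^+$. Therefore
\[
\int_{\Omega\setminus E}nz\le C\ln\frac1\rho+C\int_{B_\rho^+\setminus B_{r_1}^+}N\ln\frac\rho{|\xi|}\,d\xi=C\ln\frac1\rho+C\int_{r_1}^\rho\big(n(E_r)-4\pi\big)\frac{dr}r.
\]
In the last step we used that $n(E)=4\pi$ unless $r_1=\rho$. By \eqref{dini}, the right-hand side is at most $C\ln(2+D)$.
\end{proof}

\subsection{The coupling with the fluid}
The core sits at the wall, where the velocity vanishes. This lets us bound the coupling terms without knowing how small the core is.

\begin{lemma}\label{coupling}
If \eqref{H} holds, then for all $v\in W_0^{1,2}(\Omega;\R^2)$ and $\varepsilon>0$,
\begin{align}
\io(n+|\nabla c|^2)|v|^2&\le C\|\nabla v\|_2^2+C(2+D)^{5/6}\|v\|_{24}^2,\label{transport}\\
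\io n|v|&\le\varepsilon\|\nabla v\|_2^2+C(\varepsilon)\ln(2+D).\label{buoy}
\end{align}
\end{lemma}
\begin{proof}
Let $\Psi:=n+|\nabla z|^2$. For every admissible $\rho$,
\begin{equation}\label{whitney}
\|\Psi\|_{L^2(B_{\gamma r/2}(x))}\le C/r\qquad\text{if }0<r\le\min\{d(x),\rho\}.
\end{equation}
For $n$, this is Lemma \ref{eps}. For $\nabla z$, use \eqref{green}, with the Hardy--Littlewood--Sobolev inequality on $B_{\gamma r}(x)$ and the mass bound outside this disc.

Take $\rho=\rho_D$ and $\Omega_\rho:=\{x\in\Omega:d(x)\ge\rho\}$. Cover $\Omega\setminus\Omega_\rho$ by discs $B_j=B_{\gamma d(x_j)/2}(x_j)$ of bounded overlap, centered in that set. By \eqref{whitney}, the scaled Sobolev inequality and Hardy's inequality,
\begin{equation}\label{hardy}
\int_{\Omega\setminus\Omega_\rho}\Psi|v|^2\le\sum_j\frac C{d(x_j)}\|v\|_{L^4(B_j)}^2\le C\io\Big(|\nabla v|^2+\frac{|v|^2}{d^2}\Big)\le C\|\nabla v\|_2^2.
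\end{equation}
Covering $\Omega_\rho$ by $C\rho^{-2}$ discs, we get $\|\Psi\|_{L^2(\Omega_\rho)}\le C(2+D)^2$. Since $\io\Psi^{8/9}\le C$, H\"older's inequality gives $\|\Psi\|_{L^{12/11}(\Omega_\rho)}\le C(2+D)^{2/3}$. Finally,
\[
\|\nabla w\|_4^2\le C\|w\|_{W^{2,2}}^{5/3}\|w\|_1^{1/3}\le CD^{5/6}.
\]
These estimates imply \eqref{transport}.

For \eqref{buoy}, first note that $\int_{\Omega\setminus\Omega_\rho}n|v|\le C\|\nabla v\|_2$ by \eqref{hardy}. For the remaining part, apply \eqref{tm} and \eqref{jensen} with $\psi=n1_{\Omega_\rho}$ and $\varphi=|v|$:
\[
\int_{\Omega_\rho}n|v|\le\frac Ca\ln(2+D)+\frac{am}{8\pi}\|\nabla v\|_2^2+C\|\nabla v\|_2.
\]
Choose $a$ small and use Young's inequality.
\end{proof}

From now on $(n,c,u)$ is the solution from Lemma \ref{local}, and $M\ge\max\{m,\io c_0\}$.

\begin{lemma}\label{energy}
There are $K_0,K_1\ge1$, depending only on $\Omega,\phi,u_0,m,M,\eta,r_0$, such that
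\[
\cE:=F(n,c)+K_0\|u\|_2^2\qquad\text{and}\qquad\cR:=2+D+\|\nabla u\|_2^2
\]
have the following properties. At each time at which \eqref{H} holds,
\begin{equation}\label{ode}
\cE'\le-\tfrac14\cR+K_1,\qquad\cR\ge e^{-\cE/K_1},\qquad\Big|\ddt\io n\varphi\Big|\le K_1\|\nabla\varphi\|_\infty\sqrt{\cR}
\end{equation}
for all $\varphi\in W^{1,\infty}(\Omega)$. If \eqref{H} holds on $(t_0,t_1)\subset(0,T)$ and $\cE(t_0)<-K_1\ln(8K_1)$, then
\begin{equation}\label{length}
t_1-t_0\le8K_1e^{\cE(t_0)/K_1},\qquad\int_{t_0}^{t_1}\sqrt{\cR}\le16K_1e^{\cE(t_0)/(2K_1)}.
\end{equation}
\end{lemma}
\begin{proof}
Since $n_t=\nabla\cdot(\sqrt n\,g-nu)$ and $c_t=f-u\cdot\nabla c$,
\[
\ddt F=-D+\io\sqrt n\,g\cdot u+\io f\,u\cdot\nabla c\le-\frac D2+\frac12\io(n+|\nabla c|^2)|u|^2.
\]
By \eqref{transport} and Lemma \ref{fluid}, the last integral is at most $C\|\nabla u\|_2^2+C(2+D)^{5/6}$. Testing the fluid equation with $u$ and using \eqref{buoy} gives
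\[
\ddt\|u\|_2^2+\|\nabla u\|_2^2\le C\ln(2+D).
\]
For large $K_0$, these estimates imply the first inequality in \eqref{ode}. The second follows from Lemma \ref{loj}. The third follows from $\io|\sqrt n\,g-nu|\le\sqrt m\,(\|g\|_2+\|\sqrt n\,u\|_2)\le C\sqrt{\cR}$.

As long as $\cE<-K_1\ln(8K_1)$, we have $\cR>8K_1$, and hence $\cE'\le-\cR/8$. This condition therefore persists on $(t_0,t_1)$. Consequently
\[
(e^{\cE/K_1})'\le-\frac1{8K_1}\qquad\text{and}\qquad\sqrt{\cR}\le-8\cE'e^{\cE/(2K_1)}.
\]
Integrating both inequalities gives \eqref{length}.
\end{proof}

As a first application, we show that blow-up requires mass $4\pi$ to concentrate.

\begin{lemma}\label{bounded}
Let $t_0\in(0,T)$. If $n(B_{r_0}(x))\le4\pi-\eta$ for all $x\in\Ob$ and $t\in(t_0,T)$, then $T=\infty$ and \eqref{norm} is bounded.
\end{lemma}
\begin{proof}
We work on $(t_0,T)$, where \eqref{H} holds. Lemma \ref{eps} applies at every point with $r=\rho_D$, so $\|n\|_2\le C(2+D)^2$. By \eqref{split} and \eqref{jensen}, $F\le C\ln(2+D)+\frac12D$, and thus $\cE\le C\cR$. Now \eqref{ode} shows that $\cE$ is bounded from above. By Lemma \ref{TM} (b), $\cE$ is also bounded from below, and $\io n\ln n+\|\nabla c\|_2^2\le C$. Using \eqref{ode} again, we find $\int_I\cR\le C$ on all intervals $I$ of length at most $1$.

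Let $Q:=\io\frac{|\nabla n|^2}n$. Then $Q=\io n(n-c-f)+\io\frac{\nabla n}{\sqrt n}\cdot g$, which gives $Q\le3\|n\|_2^2+D$. For $k>1$, the embedding $W^{1,1}\hookrightarrow L^2$ applied to $(n-k)_+$ yields
\[
\|n\|_2^2\le CQ\int_{\{n>k\}}n+C(k)\le\frac{CQ}{\ln k}+C(k).
\]
Choosing $k$ large, we conclude that $\|n\|_2^2+\|\Delta c\|_2^2\le C\cR$. Finally, by the Gagliardo--Nirenberg inequality,
\[
\ddt\|n\|_2^2=-2\|\nabla n\|_2^2-\io n^2\Delta c\le C(1+\|\Delta c\|_2^2)\|n\|_2^2.
\]
The uniform Gronwall lemma bounds $\|n\|_2$, and Lemma \ref{semi} (a) applies.
\end{proof}

\subsection{The limit measure at a finite blow-up time}
It remains to describe what happens when mass does concentrate. Here we use the logarithmic testing procedure of \cite{H} locally, on the parabolic scale.

\begin{lemma}\label{limit}
If $T<\infty$ and \eqref{H} holds on $(0,T)$, then \eqref{collapse} holds for some $x_*\in\partial\Omega$ and some atomless measure $\omega_0\ge0$ with $\omega_0(\Omega)>0$.
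\end{lemma}
\begin{proof}
In this proof, constants may depend on the solution.

\emph{Step 1: Good time scales.} By \eqref{length}, $\cE(t)\ge-K_1\ln\frac{8K_1}{T-t}$ whenever $T-t\le1$. Fix $k_0\ge1$ with $2^{-k_0}<T$. For $j\ge k_0$, let $a_j$ be the integral of $\cR$ over $(T-2^{-j},T-2^{-j-1})$. Then \eqref{ode} gives $\sum_{j\le k}a_j\le Ck$. By H\"older's inequality,
\[
I_k:=2^{k/3}\int_{T-2^{-k}}^T\cR^{2/3}\le\sum_{j\ge k}2^{(k-j)/3}(1+a_j).
\]
Summing, and using $a_j\le Cj$ for $j>k'$, we get $\sum_{k=k_0}^{k'}I_k\le Ck'$. Hence there is a sequence of numbers $\tau\searrow0$ along which
\begin{equation}\label{good}
\int_{T-\tau}^T\cR^{2/3}\le C\tau^{1/3},\qquad\text{and therefore}\qquad\int_{T-\tau}^T\sqrt{\cR}\le C\sqrt\tau.
\end{equation}
By \eqref{ode}, $n(\cdot,t)$ thus converges weakly-$*$ to a measure $\omega$ as $t\nearrow T$.

\emph{Step 2: Logarithmic means.} By Lemma \ref{semi} (b) and \eqref{green}, we have $\int_{B_r(x)}|\nabla w|\le Cr$. Let $r\le\cR^{-1/2}$, so that $\|D^2w\|_2\le C/r$. Apply the embeddings $W^{1,1}\hookrightarrow L^2$ and $W^{1,4/3}\hookrightarrow L^4$ to $\nabla w$ multiplied by cutoff functions. They give first $\|\nabla w\|_{L^2(B_{2r}(x))}\le C$, and then $\|\nabla w\|_{L^4(B_r(x))}\le Cr^{-1/2}$. After enlarging $M$ in \eqref{adm}, the radius
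\[
\rho(t):=\gamma r_0\cR(t)^{-1/2}
\]
is therefore admissible for all $t$.

Let $B$ be a disc of radius $r$ such that the concentric disc $4B$ lies in $\Omega$, and let $r':=\min\{r,\rho(t)\}$. By \eqref{whitney}, \eqref{adm} and covering, $\int_{2B}|\nabla c|^4\le Cr^2(r')^{-4}$. Interpolating with Lemma \ref{semi} (b), we obtain
\[
\int_{2B}|\nabla c|^2\le C(r/r')^{4/3}\le C(1+r^2\cR)^{2/3}.
\]
Let $\zeta\in C_0^\infty(2B)$ be a rescaled, radially nonincreasing cutoff with $\zeta=1$ on $B$. Testing the first equation with $\zeta^2/n$ gives
\[
\ddt\int\zeta^2\ln n=\int(\nabla\ln n-\nabla c-u)\cdot(\zeta^2\nabla\ln n-2\zeta\nabla\zeta).
\]
So the mean $\Lambda_B:=\int\zeta^2\ln(r^2n)\big/\int\zeta^2$ satisfies
\begin{equation}\label{log}
r^2\Lambda_B'\ge\frac1C\int\zeta^2|\nabla\ln n|^2-C(1+r^2\cR)^{2/3}.
\end{equation}
Moreover, by Jensen's inequality,
\begin{equation}\label{lower}
\omega(2B)\ge\pi\limsup_{t\nearrow T}e^{\Lambda_B(t)}.
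\end{equation}
For a fixed disc $B$, \eqref{good}--\eqref{lower} already show that $\omega(\Omega)>0$.

\emph{Step 3: Surplus mass.} Suppose that $\omega$ has an atom at $y$ which is not a boundary atom of weight $4\pi$. From here on, $\tau$ is a small member of the sequence in \eqref{good}, and constants do not depend on $\tau$.

By \eqref{good}, there is a set $J\subset(T-\tau,T)$ with $|J|\ge\tau/2$ on which $\cR\le C/\tau$. So a radius $\rho_\tau=\sqrt\tau/C$ is admissible for all $t\in J$. For $L\ge1$, use \eqref{ode} with $\varphi=(1-|\cdot-y|/(L\sqrt\tau))_+$. This gives
\begin{equation}\label{envelope}
n(B_{L\sqrt\tau}(y))\ge\omega(\{y\})-C/L\qquad\text{on }(T-\tau,T).
\end{equation}
We claim that, for a suitable fixed $L$ and each $t\in J$, some set $S\subset\Omega\cap B_{L\sqrt\tau}(y)$ satisfies
\begin{equation}\label{S}
n(S)\ge1/C\qquad\text{and}\qquad\|n\|_{L^2(S)}\le C/\sqrt\tau.
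\end{equation}
There are three cases.
\begin{itemize}
\item If $y\in\Omega$, the second alternative of Lemma \ref{eps} applies throughout $B_{L\sqrt\tau}(y)$ with $r=\rho_\tau$. We take $S$ to be the whole disc, with $L$ large.
\item If $\omega(\{y\})<4\pi$, the mass of a fixed neighborhood of $y$ stays below some $4\pi-\eta'$ for $t$ near $T$. We argue in the same way, using the first alternative.
\item If $\omega(\{y\})=4\pi+3\varepsilon$ with $\varepsilon>0$, apply Lemma \ref{core} with $\rho=\rho_\tau$. By \eqref{dini} and monotonicity, $n(E_r)\le4\pi+C/\ln(\rho_\tau/r)$. Hence $n(B_{\theta\sqrt\tau}(x_0))\le4\pi+\varepsilon$ for some $\theta>0$ independent of $t$ and $\tau$. By \eqref{envelope} and \eqref{iso}, we can take $S=\Omega\cap B_{L\sqrt\tau}(y)\setminus B_{\theta\sqrt\tau}(x_0)$.
\end{itemize}

\emph{Step 4: The surplus leaves mass behind.} For $\kappa>0$ we have
\[
n(S)\le\pi L^2\kappa+\|n\|_{L^2(S)}\,|S\cap\{n\ge\kappa/\tau\}|^{1/2}.
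\]
So \eqref{S} gives $|S\cap\{n\ge\kappa/\tau\}|\ge\tau/C$, uniformly for small $\kappa$. The points of $B_{L\sqrt\tau}(y)$ within distance $\kappa\sqrt\tau$ of $\partial\Omega\cup\{y\}$ form a set of measure at most $C\kappa\tau$. Fix $\kappa$ small. Cover the rest of $\Omega\cap B_{L\sqrt\tau}(y)$ by a bounded number of discs of radius $r=\kappa\sqrt\tau/4$ centered in it. By the pigeonhole principle, there are one such disc $B$ and a set $J'\subset J$ with
\[
|J'|\ge\tau/C\qquad\text{and}\qquad|B\cap\{n\ge\kappa/\tau\}|\ge\tau/C\quad\text{for }t\in J'.
\]
We now use the weighted Poincar\'e inequality (cf.\ \cite{Moser})
\[
\int\zeta^2|\ln(r^2n)-\Lambda_B|^2\le Cr^2\int\zeta^2|\nabla\ln n|^2.
\]
With $\beta:=\ln(\kappa^3/16)$, it turns \eqref{log} into
\[
\Lambda_B'\ge\frac{1_{J'}}{C\tau}(\beta-\Lambda_B)_+^2-q(t),\qquad\text{where }q\ge0\text{ and }\int_{T-\tau}^Tq\le C\text{ by \eqref{good}}.
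\]
Thus $Y(t):=\beta-\Lambda_B(t)-\int_{T-\tau}^tq$ satisfies $Y'\le-\frac{1_{J'}}{C\tau}Y_+^2$. Whatever its initial value, $\lim_{t\nearrow T}Y(t)\le C\tau/|J'|\le C$. By \eqref{lower},
\[
\omega\big(B_{(L+1)\sqrt\tau}(y)\setminus\{y\}\big)\ge\omega(2B)\ge1/C.
\]
The left-hand side tends to $0$ as $\tau\searrow0$, a contradiction.

\emph{Step 5: Conclusion.} Every atom of $\omega$ therefore lies on $\partial\Omega$ and has weight $4\pi$. By \eqref{H} there is at most one. If there were none, then by compactness all sufficiently small discs would have mass at most $\pi$ for $t$ near $T$. Lemma \ref{bounded} would then give $T=\infty$.
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}
We can now assemble the results.

\begin{proof}[Proof of Theorem \ref{thm1}]
(i) For $m<4\pi$, apply Lemma \ref{bounded}. For $m=4\pi$, \eqref{H} holds. If $T$ were finite, Lemma \ref{limit} would give $m=4\pi+\omega_0(\Ob)>4\pi$.

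(ii) We prove a more general statement. \emph{Given $m,M,\eta,r_0$, there is $K>0$ such that $T<\infty$ whenever $n_0$ has mass $m$ and satisfies \eqref{H}, $\io c_0\le M$, and $F(n_0,c_0)\le-K$.} For $m<8\pi$, this is the second assertion of (ii).

Let $t_1\in(0,T]$ be maximal such that \eqref{H} holds on $(0,t_1)$ with the parameters $\frac\eta2,\frac{r_0}2$. Use Lemma \ref{energy} with these parameters. As $\cE(0)\le-K+K_0\|u_0\|_2^2$, the estimates \eqref{length} hold with $t_0=0$ if $K$ is large.

Let $W:=B_{r_0/2}(x)\cup B_{r_0/2}(y)$ and $\varphi:=(1-\frac2{r_0}\operatorname{dist}(\cdot,W))_+$. For large $K$ and all $t<t_1$, \eqref{ode} and \eqref{length} give
\[
n(W)\le\io n_0\varphi+\frac{32K_1^2}{r_0}e^{\cE(0)/(2K_1)}\le8\pi-\frac{3\eta}4.
\]
By continuity, $t_1=T$. So $T\le8K_1e^{\cE(0)/K_1}<\infty$.

It remains to find such data for a given $m>4\pi$. Fix $x_0\in\partial\Omega$ and put $m_1:=\min\{m,5\pi\}$. For $\lambda\in(0,1)$, let $\chi:=(1-|\cdot-x_0|/\lambda)_+$ and
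\[
n_0:=\frac{m_1\chi}{\io\chi}+\frac{m-m_1}{|\Omega|},\qquad c_0:=\frac{m_1}\pi\ln_+\frac1{\max\{|\cdot-x_0|,\lambda\}}.
\]
Then $\|c_0\|_2\le C$, and \eqref{H} holds with $\eta=1$ and some $r_0$, both uniformly in $\lambda$. Moreover,
\[
\io n_0\ln n_0\le2m_1\ln\frac1\lambda+C,\qquad\io n_0c_0\ge\frac{m_1^2}\pi\ln\frac1\lambda,\qquad\io|\nabla c_0|^2\le\frac{m_1^2}\pi\ln\frac1\lambda+C.
\]
The last estimate holds because $\Omega\cap\partial B_r(x_0)$ has length at most $\pi r+Cr^2$. Altogether,
\[
F(n_0,c_0)\le-\frac{m_1(m_1-4\pi)}{2\pi}\ln\frac1\lambda+C,
\]
which is below $-K$ for small $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
If $m<8\pi$, then \eqref{H} holds on $(0,T)$ by mass conservation. For the solutions constructed above, we have just shown that it holds on $(0,T)$ with the parameters $\frac\eta2,\frac{r_0}2$. In both cases Lemma \ref{limit} applies.
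\end{proof}

\end{document}
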